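\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bc}{\mathbf c}

\begin{document}

\title{The length spectrum marked by homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed orientable surface with a smooth metric of negative curvature is determined up to isometry by the unordered list of lengths of the closed geodesics in each homology class. Equivalently, it is determined by the abelian $L$-functions of its geodesic flow. This strengthens the theorem of Otal and Croke, in which the lengths are marked by free homotopy classes. No genericity, analyticity or closeness of the metrics is assumed.
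\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:intro}

Let $S$ be a closed connected orientable surface with a smooth Riemannian metric of negative curvature. Every non-trivial free homotopy class contains exactly one closed geodesic $\gamma$. We write $\ell(\gamma)$ for its length and $[\gamma]$ for its homology class. By a theorem of Otal \cite{O90} and Croke \cite{C90} the length, as a function on free homotopy classes, determines the metric. The mere list of all lengths does not, as the examples of Vign\'eras \cite{V80} and Sunada \cite{S85} show.

Between these two invariants lies the length spectrum marked by homology. It assigns to $h\in H_1(S;\Z)$ the multiset
\begin{equation}\label{E:spec}
\mathcal L_S(h):=\{\ell(\gamma)\mid[\gamma]=h\}.
\end{equation}
This is exactly the information contained in the $L$-functions
\begin{equation}\label{E:Lfun}
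L_S(s,\chi):=\prod_{\gamma\text{ primitive}}\bigl(1-\chi([\gamma])e^{-s\ell(\gamma)}\bigr)^{-1},
\qquad\Re s\gg0,
\end{equation}
where $\chi$ runs through the characters of $H_1(S;\Z)$. The number of closed geodesics in a single homology class grows at the full exponential rate \cite{KS90}, and \eqref{E:spec} does not say which of them has which length.

We will show that nevertheless \eqref{E:spec} determines every negatively curved surface up to isometry, see Theorem~\ref{T:main}. The theorem of Otal and Croke enters at the very end. The work lies in recovering a marking.

The idea is the following. There is a simple closed geodesic $b$ such that, for large $n$, all nearly shortest geodesics in the class $n[b]+h$ wind around $b$ except for a bounded number of excursions. The exponentially small terms in their lengths involve the positions of the homoclinic orbits of $b$ on its unstable manifold. For a general metric these terms may coincide or cancel, so they cannot simply be read off. We get around this by inserting a large number of excursions of least possible cost. Counting excursions then shows that cancellation can occur at a bounded number of places only, and two consecutive places without it suffice.

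In Section~\ref{S:pre} we collect facts on the circle at infinity and on minimizing cycles, and we choose $b$. Section~\ref{S:hom} treats the homoclinic geodesics of $b$. In Section~\ref{S:rig} we state the rigidity theorem and deduce it from a correspondence between the homoclinic geodesics of two surfaces, Proposition~\ref{P:corr}. That correspondence is constructed in Section~\ref{S:corr}.

We know of no earlier result that determines an arbitrary negatively curved surface from lengths which are not marked by homotopy. Gogolev and Rodriguez Hertz \cite{GRH1} showed that it suffices to know the lengths of the geodesics in one homology class, but there each length is still labelled by its homotopy class. Marked rigidity has been extended to Anosov surfaces in \cite{GLP}. For the unmarked spectrum, Wolpert \cite{W79} proved that a generic hyperbolic surface is determined among hyperbolic surfaces. In variable curvature, local rigidity has recently been obtained near metrics with exponentially separated lengths \cite{DDRO}, see also \cite{DK}, and near hyperbolic metrics \cite{H26}. Our result is a geometric counterpart of the theorem of Cornelissen, de Smit, Li, Marcolli and Smit \cite{CSLMS} that a global field is determined by its Dirichlet $L$-series.

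Two of our tools are borrowed. Expanding periods along a homoclinic orbit is an established technique in marked rigidity problems, see \cite{BDKL,GRH2}. The arguments on minimizing cycles come from the theory of the stable norm \cite{F74,B90,M97}. We include proofs of the versions we need.

\section{Preliminaries}\label{S:pre}

Surfaces are closed, connected and orientable, and carry a smooth metric of negative curvature. We write $\tilde S$ for the universal covering of $S$, $\Gamma$ for the deck group and $\partial$ for the circle at infinity. Closed geodesics are oriented and need not be primitive, so they correspond to the non-trivial conjugacy classes in $\Gamma$. The attracting and repelling fixed points of $\gamma\in\Gamma$ are denoted by $\gamma^+$ and $\gamma^-$. The group $\Gamma$ acts properly and cocompactly on triples of distinct points of $\partial$. In particular, it is closed and discrete in the homeomorphism group of $\partial$.

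\subsection*{The circle at infinity}

The weak stable and unstable foliations of the geodesic flow are of class $C^1$, see \cite{HP75}. Hence $\partial$ has a $\Gamma$-invariant $C^1$-structure, and the Liouville form on the space of geodesics becomes a continuous, $\Gamma$-invariant, nowhere vanishing bilinear pairing
$$
\Omega:T_\zeta\partial\times T_\xi\partial\to\R,\qquad\zeta\neq\xi.
$$
For horoballs $B_\zeta$, $B_\xi$ with distinct centers $\zeta$, $\xi$ let $D(B_\zeta,B_\xi)$ be their signed distance. By Otal's formula \cite{O92} we can normalize $\Omega$ so that it is symmetric and
\begin{equation}\label{E:cross}
D(B_\zeta,B_\xi)+D(B_{\zeta'},B_{\xi'})-D(B_\zeta,B_{\xi'})-D(B_{\zeta'},B_\xi)
=-\int_\zeta^{\zeta'}\!\!\int_\xi^{\xi'}\Omega
\end{equation}
whenever the two arcs of integration are disjoint. The left hand side, the cross ratio, depends only on the four centers. It is continuous wherever $\{\zeta,\zeta'\}\cap\{\xi,\xi'\}=\emptyset$.

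A \emph{chart at} $\xi\in\partial$ is a primitive of the one form $\Omega(t,\cdot)$ on $\partial\setminus\{\xi\}$, where $0\neq t\in T_\xi\partial$. Any two charts at $\xi$ differ by an affine map.

A chart maps $\partial\setminus\{\xi\}$ onto $\R$. To see this let $\zeta_n\to\xi$, and choose $\gamma_n\in\Gamma$ which move the triples $(\xi,\zeta_0,\zeta_n)$ into a compact set. By invariance, $|\int_{\zeta_0}^{\zeta_n}\Omega(t,\cdot)|$ is comparable to $|\gamma_nt|$. The latter is comparable to the norm, near the center of the triple, of a fixed unstable Jacobi field along the geodesic from $\zeta_0$ to $\xi$. So it tends to infinity.

Thus a chart is a homeomorphism $\partial\to\R\cup\{\infty\}$. It depends continuously on the vector $t$ and on the point where it vanishes.

\subsection*{Minimizing cycles}

A \emph{cycle} is a finite collection of closed piecewise geodesic curves. Let $\|h\|$ be the least length of a cycle in the class $h\in H_1(S;\Z)$. A \emph{minimizer} of $h$ is a finite multiset of closed geodesics of total class $h$ and total length $\|h\|$. A minimizer has no transverse crossings, since these could be resolved and shortened. Every part of a minimizer is a minimizer of its own class, and may be exchanged for any other minimizer of that class.

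\begin{lemma}\label{L:level}
Every cycle $z$ of class $Nh$ is a sum of $N$ cycles of class $h$ which together traverse each oriented arc at most as often as $z$ does. In particular, $\|Nh\|=N\|h\|$.
\end{lemma}

\begin{proof}
The lift of $z$ to $\tilde S$ is the boundary of an integer valued function $f$. We have $f\circ\gamma=f+N\theta(\gamma)$, where $\theta$ is the intersection number with $h$. Write $f=\sum_{j=0}^{N-1}\lfloor(f+j)/N\rfloor$. The boundary of each summand descends to a cycle of class $h$, and across any arc no two summands jump in opposite directions.
\end{proof}

Call $h\neq0$ \emph{indecomposable} if each of its minimizers is a single geodesic.

\begin{lemma}\label{L:near}
Let $h$ be indecomposable, and let $U$ be a neighborhood of the union of its minimizers. Every cycle of class $h$ whose length is close enough to $\|h\|$ contains a closed curve which lies in $U$ and is homotopic to a minimizer.
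\end{lemma}

\begin{proof}
The total lengths of collections of closed geodesics form a discrete set. So straightening the cycle gives a minimizer, and exactly one of its curves is not contractible. This curve is almost shortest in its homotopy class. By Arzel\`a--Ascoli it is close to the geodesic in that class.
\end{proof}

\begin{lemma}\label{L:unique}
There is an indecomposable class with only one minimizer.
\end{lemma}

\begin{proof}
In a minimizer with the largest possible number of components, every component has indecomposable class. So such classes exist. By Lemma~\ref{L:level} the union of two minimizers of the same class is a minimizer. Hence the minimizers of an indecomposable class are simple, non-separating and pairwise disjoint. Any two of them cut $S$ into two subsurfaces of positive genus.

Suppose every indecomposable class has at least two minimizers. Among all the subsurfaces just described choose $\Sigma$ of least genus, and let $c$ and $c'$ be its boundary geodesics. No other minimizer of $[c]$ meets $\Sigma$. Let $d$ be a simple closed geodesic in the interior of $\Sigma$ which does not separate $\Sigma$. Then $[d]$ does not lie in the image $H_0$ of the first homology of $\overline{S\setminus\Sigma}$.

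Let $z$ be a minimizer of $N[c]+[d]$ with the largest number of components. The cycle $z+d^{-1}$ has class $N[c]$ and length at most $N\ell(c)+2\ell(d)$. For large $N$, Lemmas~\ref{L:level} and \ref{L:near} show that it contains a closed curve which avoids $d$ and is homotopic to a minimizer of $[c]$. So this minimizer is a component of $z$. It can be exchanged for $c$ or for $c'$. Hence no other component of $z$ crosses $c$ or $c'$.

Some component $d_1$ of $z$ has class outside $H_0$, and so lies in the interior of $\Sigma$. The class $[d_1]$ is indecomposable and has a second minimizer $d_2$. Exchanging $d_1$ for $d_2$ we see that $d_2$ lies in the interior of $\Sigma$ too. As $\overline{S\setminus\Sigma}$ is connected, one side of $d_1\cup d_2$ is contained in the interior of $\Sigma$. By Gauss--Bonnet it has smaller genus than $\Sigma$, a contradiction.
\end{proof}

Fix a class $h_0$ as in Lemma~\ref{L:unique}, and let $b\in\Gamma$ represent its minimizer. This is a simple non-separating geodesic, so $b$ and $h_0$ are primitive. Consider the convex set
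$$
P:=\{\omega\in H^1(S;\R)\mid\omega(h_0)=\|h_0\|,\ \omega(h)\leq\|h\|\text{ for all }h\}.
$$
Given $\omega\in P$, the \emph{excess} of a closed geodesic is $E(\gamma):=\ell(\gamma)-\omega([\gamma])\geq0$.

\begin{lemma}\label{L:coerc}
The set $P$ has interior points in the hyperplane $\omega(h_0)=\|h_0\|$. For every interior point $\omega$ the following hold.
\begin{enumerate}
\item[(i)] There is $\epsilon_0>0$ such that $E(\gamma)\geq\epsilon_0$ unless $\gamma$ is conjugate to a positive power of $b$.
\item[(ii)] For every $C$ there is a finite set $F\subset\Gamma$ such that each $\gamma$ with $E(\gamma)\leq C$ is conjugate to a product of a bounded number of factors $vb^k$ with $v\in F$ and $k\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be an embedded collar of width $2r$ about the geodesic $b$. Choose $\rho:S\to[0,1]$ which vanishes near $b$ and equals $1$ outside the collar of width $r$. Multiply the line element by $1-\tau\rho$, and let $\|\cdot\|_\tau$ be the least length of cycles in the new metric. For small $\tau>0$, Lemma~\ref{L:near} gives $\|h_0\|_\tau=\|h_0\|$. By Lemma~\ref{L:level}, $\|\cdot\|_\tau$ extends to a seminorm on $H_1(S;\R)$. The Hahn--Banach theorem provides $\omega_0\in P$ with
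$$
\ell(\gamma)-\omega_0([\gamma])\geq\tau\int_\gamma\rho\,ds.
$$
A cohomology class which vanishes on $h_0$ is represented by a form which vanishes on $U$. So its value on $[\gamma]$ is bounded by a multiple of $\int_\gamma\rho\,ds$. It follows that $\omega_0$ is an interior point of $P$.

Any interior point $\omega$ is a convex combination of $\omega_0$, with positive weight, and another point of $P$. Hence $E(\gamma)\geq\tau'\int_\gamma\rho\,ds$ for some $\tau'>0$. Each exit from $U$ contributes at least $r$ to this integral, and a closed geodesic which stays in $U$ is a power of $b$. This gives (i).

If $E(\gamma)\leq C$, then the number of exits and the time spent outside $U$ are bounded. So $\gamma$ is conjugate to a product of a bounded number of factors $v_jb^{k_j}$, with the $v_j$ in a finite set and $\ell(\gamma)=\ell(b)\sum|k_j|+O(1)$. Since $\omega([\gamma])=\ell(b)\sum k_j+O(1)$, the negative exponents are bounded. They can be absorbed into the $v_j$.
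\end{proof}

\section{Homoclinic geodesics}\label{S:hom}

We keep $b$, and fix an interior point $\omega$ of $P$. For $u\in\Gamma\setminus\langle b\rangle$ the geodesic from $b^-$ to $ub^+$ projects to a geodesic on $S$ which is asymptotic to $b$ at both ends. It depends only on the double coset $\langle b\rangle u\langle b\rangle$. We call these double cosets \emph{homoclinics}, and denote the set of them by $\D$.

\subsection*{Coordinates}

Choose $t^\pm\in T_{b^\pm}\partial$ with $\Omega(t^-,t^+)=1$, and consider the charts
$$
x(\xi):=\int_{b^+}^\xi\Omega(t^-,\cdot),\qquad y(\zeta):=\int_{b^-}^\zeta\Omega(\cdot,t^+)
$$
at $b^-$ and $b^+$, respectively. There is $\lambda>1$ with $bt^\pm=\lambda^{\mp1}t^\pm$, so that $x\circ b=\lambda^{-1}x$ and $y\circ b=\lambda y$. Let $B^\pm$ be horoballs at $b^\pm$ with $D(B^-,B^+)=0$. For $u\in\Gamma\setminus\langle b\rangle$ set
\begin{gather*}
x(u):=x(ub^+),\qquad y(u):=y(u^{-1}b^-),\qquad p(u):=\Omega(t^-,ut^+),\\
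e(u):=D(B^-,uB^+)-\omega([u]),\qquad I(u):=x(u)y(u)/p(u).
\end{gather*}
The numbers $x(u)$, $y(u)$ and $p(u)$ are finite and non-zero. Note that $p(u)$ is the derivative of $u$ at $b^+$ in the coordinate $x$. Replacing $u$ by $b^iub^j$ multiplies the three numbers by $\lambda^{-i}$, $\lambda^{-j}$ and $\lambda^{-i-j}$, respectively. So on $\D$ they take values in the group
$$
A:=\R^\times/\lambda^\Z,
$$
whereas $I$ and the \emph{excess} $e$ are real valued functions on $\D$.

Replacing $(b,\omega,t^\pm)$ by $(b^{-1},-\omega,t^\mp)$ we obtain the \emph{reversed} set of homoclinics $\bar\D$. The map $u\mapsto u^{-1}$ identifies $\D$ with $\bar\D$. It preserves $e$, $p$ and $I$, interchanges $x$ with $y$, and reverses the order of products.

\begin{lemma}\label{L:inj}
The maps $x,y:\D\to A$ are injective, and $I:\D\to\R$ has finite fibers.
\end{lemma}

\begin{proof}
The first claim holds because $\langle b\rangle$ is the stabilizer of $b^+$, and of $b^-$. For the second choose representatives with $|x(u)|,|y(u)|\in[1,\lambda)$. If $I(u)$ is given, then the vector $ut^+$ lies in a compact set of non-zero vectors based away from $b^-$. Since
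$$
y(u^{-1}\zeta)=y(u)+\int_{b^-}^\zeta\Omega(\cdot,ut^+),
$$
the element $u^{-1}$ lies in a compact set of homeomorphisms of $\partial$. Such a set meets $\Gamma$ in finitely many points.
\end{proof}

\begin{lemma}\label{L:asy}
Let $u,v\in\Gamma\setminus\langle b\rangle$, where $u$ is fixed and $x(v)$ stays bounded. As $k\to\infty$,
\begin{align}
e(ub^kv)&=e(u)+e(v)-y(u)x(v)\lambda^{-k}(1+o(1)),\label{E:e}\\
x(ub^kv)&=x(u)+p(u)x(v)\lambda^{-k}(1+o(1)),\label{E:x}\\
E(ub^k)&=e(u)-y(u)x(u)\lambda^{-k}(1+o(1)).\label{E:E}
\end{align}
If $u_1,\dotsc,u_r\in\Gamma\setminus\langle b\rangle$ are fixed and all $k_j\to\infty$, then $e(\gamma)$ and $E(\gamma)$ tend to $\sum e(u_j)$ for $\gamma=u_1b^{k_1}\cdots u_rb^{k_r}$.
\end{lemma}

\begin{proof}
In the coordinates $(y,x)$ the density of $\Omega$ is continuous, and equal to $1$ on both axes. Let $Q(y,x)$ be its integral over $[0,y]\times[0,x]$. Then $Q(y,x)=xy(1+o(1))$ if one variable tends to zero while the other stays bounded. Applying \eqref{E:cross} to the horoballs $B^-$, $u^{-1}B^-$, $B^+$ and $b^kvB^+$ gives
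$$
e(ub^kv)=e(u)+e(v)-Q\bigl(y(u),\lambda^{-k}x(v)\bigr),
$$
hence \eqref{E:e}. Formula \eqref{E:x} expresses the differentiability of $u$ at $b^+$.

Now let $\gamma=u_1b^{k_1}\cdots u_rb^{k_r}$. By induction we have $e(\gamma)\to\sum e(u_j)$ and $x(\gamma)\to x(u_1)$. For large exponents $\gamma^{-1}$ maps any given small arc about $b^-$ into itself. Hence $\gamma^-\to b^-$, and $\gamma^-=\gamma^{-1}\gamma^-$ yields $y(\gamma^-)=y(u_r)\lambda^{-k_r}(1+o(1))$. If $B$ is a horoball at $\gamma^-$, then $D(B,\gamma B^+)-D(B,B^+)=\ell(\gamma)$. Therefore
\begin{equation}\label{E:closed}
E(\gamma)-e(\gamma)=D(B^-,B^+)+D(B,\gamma B^+)-D(B^-,\gamma B^+)-D(B,B^+).
\end{equation}
By \eqref{E:cross} this equals $-Q(y(\gamma^-),x(\gamma))$, and the remaining claims follow.
\end{proof}

Equation \eqref{E:closed} holds for every $\gamma\notin\langle b\rangle$. Applying it to $\gamma^n$ and using the continuity of the cross ratio we obtain
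\begin{equation}\label{E:power}
e(\gamma^n)=nE(\gamma)+O(1)\qquad\text{as }n\to+\infty.
\end{equation}

\subsection*{Splitting}

We fix a non-principal ultrafilter on $\N$. Limits of sequences of homoclinics or closed geodesics are taken along it, and ``almost all'' refers to it.

\begin{lemma}\label{L:split}
We have $e\geq\epsilon_0$ on $\D$. If $u(n)\in\D$ has bounded excess, then there are $u_1,\dotsc,u_r\in\Gamma\setminus\langle b\rangle$ and exponents $k_j(n)\to\infty$ such that
\begin{equation}\label{E:split}
u(n)=u_1b^{k_1(n)}u_2\cdots b^{k_{r-1}(n)}u_r\qquad\text{in $\D$, for almost all $n$.}
\end{equation}
Likewise, closed geodesics of bounded positive excess whose lengths tend to infinity are of the form $u_1b^{k_1(n)}\cdots u_rb^{k_r(n)}$ for almost all $n$, with $r\geq1$.
\end{lemma}

\begin{proof}
If $e(u)<\epsilon_0$, then $E(ub^k)=0$ for all large $k$ by Lemma~\ref{L:coerc}(i). This contradicts \eqref{E:E}.

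The homoclinic geodesic of $u$ is the limit of the closed geodesics $ub^k$. So the bounds in the proof of Lemma~\ref{L:coerc}(ii) apply to it, and homoclinics of bounded excess are represented by products as in that statement. For almost all $n$ the factors from $F$ are the same, and each exponent is constant or tends to infinity. Now combine the factors which are separated by constant exponents, and absorb those which lie in $\langle b\rangle$ into the adjacent powers of $b$. Closed geodesics are treated in the same way.
\end{proof}

We call $u_1,\dotsc,u_r$ in \eqref{E:split} the \emph{parts} of the sequence, and say that it \emph{splits} if $r\geq2$. The excess of $u(n)$ tends to the sum of the excesses of the parts.

Let $\epsilon:=\inf_\D e>0$. A sequence with $e\leq3\epsilon/2$ cannot split, so there are only finitely many such homoclinics. Thus the infimum is attained. We call $u$ \emph{minimal} if $e(u)=\epsilon$. There are finitely many minimal homoclinics, and there is $\delta>0$ such that all others have excess at least $\epsilon+\delta$.

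\section{The rigidity theorem}\label{S:rig}

\begin{theorem}\label{T:main}
Let $S$ and $S'$ be closed connected orientable surfaces with smooth metrics of negative curvature. Suppose $\varphi:H_1(S';\Z)\to H_1(S;\Z)$ is an isomorphism such that $\mathcal L_{S'}(h)=\mathcal L_S(\varphi h)$ for all $h$. Then there is an isometry $S'\to S$ which induces $\varphi$ or $-\varphi$.
\end{theorem}

The sign cannot be avoided, because $\mathcal L_S(h)=\mathcal L_S(-h)$. We do not assume that $\varphi$ respects the intersection forms.

\begin{corollary}
Let $\varphi:H_1(S';\Z)\to H_1(S;\Z)$ be an isomorphism such that $L_{S'}(s,\chi\circ\varphi)=L_S(s,\chi)$ for all characters $\chi$ of finite order. Then $S$ and $S'$ are isometric.
\end{corollary}

\begin{proof}
The Dirichlet series $\log L_S(s,\chi)$ determine, for each length and each homology class, the number of closed geodesics, a $k$-fold iterate being counted with weight $1/k$. By induction on the length they determine the numbers of primitive geodesics, and hence $\mathcal L_S$.
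\end{proof}

\subsection*{Comparing homoclinics}

Assume the hypothesis of Theorem~\ref{T:main}, and identify the two homology groups by $\varphi$. There is a bijection between the closed geodesics of the two surfaces which preserves length and class. So $\|\cdot\|$ is the same for both, and a class $h_0$ as in Lemma~\ref{L:unique} for $S$ is such a class for $S'$ too. Let $b\in\Gamma$ and $a\in\Gamma'$ represent its minimizers. The two sets $P$ coincide. We choose an interior point $\omega$ which is \emph{injective} on $H_1(S;\Z)$; this excludes only countably many hyperplanes. Objects belonging to $S'$ carry a prime where there is a risk of confusion.

\begin{lemma}\label{L:transfer}
The excess of a homoclinic of either surface is a sum of excesses of homoclinics of the other. Moreover, $\epsilon=\epsilon'$ and $\lambda=\lambda'$.
\end{lemma}

\begin{proof}
Let $w\in\D'$, and let $\gamma_n$ be a closed geodesic on $S$ with the length and the class of $wa^n$. Then $E(\gamma_n)=E(wa^n)\to e(w)$. Lemmas~\ref{L:split} and \ref{L:asy} give the first claim, and $\epsilon=\epsilon'$ follows by symmetry. If $w$ is minimal, then $\gamma_n=ub^{k(n)}$ with $u$ minimal. Comparing homology classes shows that $k(n)-n$ is constant. Now \eqref{E:E}, applied on both surfaces, gives $\lambda=\lambda'$.
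\end{proof}

The following proposition is the core of the argument. It will be proved in Section~\ref{S:corr}.

\begin{proposition}\label{P:corr}
After reversing $\D$ or $\D'$ if necessary, there are a non-empty finite set $K\subset A$, a constant $C$, and for each $w\in\D'$ a permutation $\kappa\mapsto\kappa\cdot w$ of $K$, with the following property. For all $\kappa\in K$ and $w\in\D'$ there is $u\in\D$ such that
\begin{equation}\label{E:corr}
x(u)=\kappa\,x(w),\quad y(u)=\frac{y(w)}{\kappa\cdot w},\quad I(u)=I(w),\quad|e(u)-e(w)|\leq C.
\end{equation}
\end{proposition}

\subsection*{Affine maps between the circles}

Call a homeomorphism $f:\partial'\to\partial$ \emph{affine at} $\zeta$ if it is affine with respect to charts at $\zeta$ and $f\zeta$. This means that $f$ is of class $C^1$ away from $\zeta$, and that there is a linear isomorphism $f_\zeta:T_\zeta\partial'\to T_{f\zeta}\partial$ with
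$$
\Omega(f_\zeta t,df\,s)=\Omega'(t,s),\qquad t\in T_\zeta\partial',\ s\in T_\xi\partial',\ \xi\neq\zeta.
$$
Such a map is determined by $f_\zeta$ and the image of one further point. These data may be prescribed freely, and $f$ depends continuously on them.

If $f$ is affine at $\zeta$ and $\xi\neq\zeta$, let $T_{\zeta\xi}f$ be the map which is affine at $\xi$, has linear part $df_\xi$ there, and sends $\zeta$ to $f\zeta$. It agrees with $f$ at $\zeta$ and at $\xi$, and its derivative at $\zeta$ is $f_\zeta$. Hence $T_{\xi\zeta}T_{\zeta\xi}f=f$. The operation is compatible with the actions of $\Gamma$ and $\Gamma'$, and it is continuous in the data.

\subsection*{Proof of Theorem~\ref{T:main}}

Choose representatives in $\R^\times$ for the elements of $K$. For $\kappa\in K$ define homeomorphisms $F_\kappa,G_\kappa:\partial'\to\partial$ by
$$
x\circ F_\kappa=\kappa x',\qquad y\circ G_\kappa=y'/\kappa.
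$$
Then $F_\kappa$ is affine at $a^-$, and $G_\kappa$ is affine at $a^+$ with linear part $t'^+\mapsto\kappa t^+$. Both send $a^\pm$ to $b^\pm$.

Let $w\in\Gamma'\setminus\langle a\rangle$ and $\kappa':=\kappa\cdot w$. Choose the representative $u\in\Gamma$ for which the first two equations in \eqref{E:corr} hold in $\R^\times$. They say that $uG_{\kappa'}w^{-1}$ agrees with $F_\kappa$ at $wa^+$ and at $a^-$. The third equation becomes $\kappa'p(u)=\kappa p(w)$. It says that the linear part of $uG_{\kappa'}w^{-1}$ at $wa^+$ is the derivative of $F_\kappa$. Thus
\begin{equation}\label{E:T}
T_{a^-,wa^+}F_\kappa=uG_{\kappa'}w^{-1}.
\end{equation}

Fix $\kappa\in K$ and put $F:=F_\kappa$. We claim that the left hand side of \eqref{E:T} equals $F$. Let $\gamma\in\Gamma'\setminus\langle a\rangle$ and $\zeta:=\gamma^{-1}a^-$. The homeomorphism
$$
f^\xi:=T_{\xi\zeta}T_{a^-\xi}F
$$
depends continuously on $\xi\in\partial'\setminus\{a^-,\zeta\}$. Suppose $\xi=wa^+$ with $w,\gamma w\notin\langle a\rangle$; such points are dense. Since $\gamma w$ permutes $K$, there is $\kappa_1\in K$ with $\kappa_1\cdot(\gamma w)=\kappa'$. Applying \eqref{E:T} to $\kappa_1$ and $\gamma w$ we find $u_1\in\Gamma$ with
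$$
T_{\zeta\xi}(F_{\kappa_1}\gamma)=u_1G_{\kappa'}w^{-1}.
$$
Therefore $f^\xi=uu_1^{-1}F_{\kappa_1}\gamma$. So for a dense set of $\xi$ the map $f^\xi$ lies in the closed discrete set $\bigcup_{\kappa_1\in K}\Gamma F_{\kappa_1}\gamma$.

It follows that $f^\xi$ is constant on each of the two arcs of $\partial'\setminus\{a^-,\zeta\}$. As $f^\xi(\xi)=F(\xi)$, this constant map agrees with $F$ on the arc, and hence at its end point $\zeta$. We conclude that
$$
(T_{a^-\xi}F)(\zeta)=f^\xi(\zeta)=F(\zeta).
$$
The points $\zeta$ are dense, so the claim follows. Now \eqref{E:T} reads
\begin{equation}\label{E:F}
Fw=uG_{\kappa'}.
\end{equation}

By \eqref{E:F} and $Fa=bF$, the coset $\Gamma F$ has a finite orbit under right multiplication by $\Gamma'$. So there are a subgroup $\Gamma'_1\subseteq\Gamma'$ of finite index and an injective homomorphism $\iota:\Gamma'_1\to\Gamma$ with $F\gamma=\iota(\gamma)F$. The image of $\iota$ has finite index, since subgroups of infinite index in $\Gamma$ are free.

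If $w\in\Gamma_1'\setminus\langle a\rangle$, then \eqref{E:F} shows $ub^+=\iota(w)b^+$. So $u=\iota(w)$ in $\D$, and $|e(\iota w)-e(w)|\leq C$. Taking $w=\gamma^n$ and using \eqref{E:power} we get $E(\iota\gamma)=E(\gamma)$ for all $\gamma\in\Gamma'_1\setminus\langle a\rangle$. By conjugation this extends to all non-trivial $\gamma\in\Gamma_1'$. Apply it to $\gamma$ and to $\gamma^{-1}$, and recall that $\omega$ is injective. This gives
$$
\ell(\iota\gamma)=\ell(\gamma),\qquad[\iota\gamma]=\sigma[\gamma],
$$
where the fixed sign $\sigma$ accounts for the reversals in Proposition~\ref{P:corr}.

The theorem of Otal \cite{O90} and Croke \cite{C90} states that a length preserving isomorphism between the fundamental groups of two closed negatively curved surfaces is induced by an isometry. We obtain a $\iota$-equivariant isometry $\Psi:\tilde S'\to\tilde S$.

It remains to pass from the finite coverings to the surfaces themselves. Integration of harmonic one forms defines a harmonic map $J:\tilde S\to H_1(S;\R)$ with $J\circ\gamma=J+[\gamma]$. By Abel's theorem it induces an injection of $S$ into the torus $H_1(S;\R)/H_1(S;\Z)$. The same holds for $S'$. The map $J\circ\Psi-\sigma J'$ is harmonic and $\Gamma'_1$-invariant, hence constant. So two points of $\tilde S'$ are $\Gamma'$-equivalent if and only if their images under $\Psi$ are $\Gamma$-equivalent. Thus $\Psi$ descends to an isometry $S'\to S$, and this isometry induces $\sigma\varphi$ in homology. \qed

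\section{Construction of the correspondence}\label{S:corr}

We now prove Proposition~\ref{P:corr}. Apart from Section~\ref{S:hom} we will only use Lemma~\ref{L:transfer}. The constant $\delta$ is chosen to work for both surfaces.

\subsection*{Chains}

A \emph{chain} is a finite sequence $\bw=(w_1,\dotsc,w_q)$ in one of the four sets $\D$, $\bar\D$, $\D'$, $\bar\D'$. Its excess is $e(\bw):=\sum e(w_j)$. Its \emph{word} is the sequence of the \emph{letters}
$$
c_j:=\frac{p(w_j)\,x(w_{j+1})}{x(w_j)}\in A,\qquad1\leq j<q.
$$
By Lemma~\ref{L:inj} a chain is determined by its first entry and its word. Two chains $\bu$ and $\bw$ are \emph{congruent} if they have the same word and $I(u_j)=I(w_j)$ for all $j<q$. Multiplying $c_j$ by $I(w_j)$ we see that then
\begin{equation}\label{E:cong}
y(u_j)x(u_{j+1})=y(w_j)x(w_{j+1})\qquad\text{in $A$, for $j<q$.}
\end{equation}

Fix a minimal homoclinic $m_0\in\D'$ and put $c_*:=p(m_0)$. Let $M$ be the set of all homoclinics, in any of the four sets, which lie on a periodic sequence of minimal homoclinics all of whose letters equal $c_*$. This set is finite and contains $m_0$. A chain is \emph{rooted} if its first entry belongs to $M$.

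\begin{proposition}\label{P:key}
For every rooted chain $\bw$ of one surface there is a rooted chain $\bu$ of the other surface which has the same word, satisfies $e(\bu)\leq e(\bw)$, and is congruent to $\bw$ if equality holds.
\end{proposition}

\begin{proof}
By symmetry assume that $\bw$ lies in $\D'$. Let $N$ be large, depending on $e(\bw)$, and index the chain as $\bw=(w_N,\dotsc,w_q)$. Since it is rooted, we can extend it by minimal homoclinics $w_0,\dotsc,w_{N-1}$ so that the first $N$ letters equal $c_*$. Fix representatives in $\Gamma'$ and define
$$
z_q:=w_q,\qquad z_j:=w_ja^{n_j}z_{j+1}\quad(0\leq j<q).
$$
Thus $z_j$ depends on $n_j,\dotsc,n_{q-1}$. We will let $n_0$ tend to infinity first, then $n_1$, and so on. The limit $n_j\to\infty$ is called \emph{step} $j$. All statements are understood to hold for almost all $n_{q-1}$, for almost all $n_{q-2}$, and so on, with the quantifiers in this order. In this sense a quantity with only finitely many possible values is constant.

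\emph{The lists $\U_j$.}
By Lemma~\ref{L:transfer} there is a non-empty finite list $\U_0$ of elements of $\D$, depending on $n_0,\dotsc,n_{q-1}$, with total excess $e(z_0)$. Given $\U_j$, apply Lemma~\ref{L:split} to each member in step $j$, and let $\U_{j+1}$ be the list of all parts. It depends on $n_{j+1},\dotsc,n_{q-1}$. By Lemma~\ref{L:asy} the total excess of $\U_j$ is
\begin{equation}\label{E:total}
e(w_0)+\dotsb+e(w_{j-1})+e(z_j).
\end{equation}
The lengths of the lists are bounded. So we may regard these lengths, and the number of parts of each member, as constant.

By \eqref{E:e} the quantity \eqref{E:total} differs from its limit in step $j$. Hence at least one member splits in every step. Call a step \emph{simple} if exactly one member splits, and into exactly two parts. If step $j$ is simple and this member is $ub^kv$, then \eqref{E:e} on both surfaces gives
\begin{equation}\label{E:simple}
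y(u)x(v)\lambda^{-k}=y(w_j)x(z_{j+1})\lambda^{-n_j}.
\end{equation}
Indeed, the quotient of the two sides tends to $1$, and it is a power of $\lambda$ times a number independent of $n_j$.

The last list $\U_q$ has total excess $N\epsilon+e(\bw)$. Its length is at least $q+1$ plus the number of steps which are not simple. Since $q\geq N$ we conclude:
\begin{enumerate}
\item[(a)] at most $e(\bw)/\epsilon$ steps are not simple;
\item[(b)] at most $e(\bw)/\delta$ members of $\U_q$ are not minimal.
\end{enumerate}

\emph{Following a member through one step.}
Let $j<q$, and suppose a member $v_j$ of $\U_j$ satisfies
\begin{equation}\label{E:hyp}
x(v_j)=\kappa_j\,x(z_j)\quad\text{in $A$, with $\kappa_j$ independent of $n_j$.}
\end{equation}
By \eqref{E:x} the right hand side converges in step $j$, and differs from its limit. So $v_j$ splits. Write $v_j=u_jb^kv_{j+1}\cdots$, where $u_j$ and $v_{j+1}$ are the first two parts. Compare the limits and the leading corrections in \eqref{E:hyp}, using \eqref{E:x} on both sides. Further parts of $v_j$ only affect the term $o(1)$. We obtain
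\begin{gather}
x(u_j)=\kappa_j\,x(w_j)\quad\text{in $A$,}\label{E:lim}\\
\frac{p(u_j)\,x(v_{j+1})}{x(u_j)}\,\lambda^{-k}=\frac{p(w_j)\,x(z_{j+1})}{x(w_j)}\,\lambda^{-n_j}.\label{E:next}
\end{gather}
The second equation is exact for the same reason as \eqref{E:simple}. If step $j$ is simple, then dividing \eqref{E:simple} by \eqref{E:next} gives
\begin{equation}\label{E:I}
I(u_j)=I(w_j).
\end{equation}

Suppose in addition that $u_j\in\D$ is constant, that is, independent of all the variables. Then \eqref{E:next} gives \eqref{E:hyp} for $v_{j+1}$, with the constant
\begin{equation}\label{E:kappa}
\kappa_{j+1}=\frac{x(u_j)\,p(w_j)}{p(u_j)\,x(w_j)}.
\end{equation}
By \eqref{E:lim} and the injectivity of $x$, the next part $u_{j+1}$ is then constant as well. So the process continues to the end, whether or not the later steps are simple. With $u_q:=v_q$ we obtain constant homoclinics $u_j,\dotsc,u_q$. These never split again, so they occupy distinct places in $\U_q$. By \eqref{E:lim} and \eqref{E:kappa} they form a chain with the same word as $(w_j,\dotsc,w_q)$.

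\emph{Starting the process.}
By (a) there are two consecutive simple steps $i-1$ and $i$, with $i$ bounded in terms of $e(\bw)$. Let $u$ and $v$ be the two parts produced in step $i-1$. By \eqref{E:simple},
$$
y(u)x(v)=y(w_{i-1})x(z_i)\qquad\text{in $A$.}
$$
The right hand side is not constant in step $i$. So one of $u$ and $v$ splits in that step, and the other does not. Reversing $\D$ if necessary, we may assume that $v$ splits. Then \eqref{E:hyp} holds for $v_i:=v$ with $\kappa_i=y(w_{i-1})/y(u)$. As step $i$ is simple, \eqref{E:I} and Lemma~\ref{L:inj} confine $u_i$ to a finite set. Hence $u_i$ is constant, and we obtain a chain $(u_i,\dotsc,u_q)$ as above.

\emph{Conclusion.}
The letters of $(u_i,\dotsc,u_N)$ all equal $c_*$. If $N$ is large, then by (b) this chain contains a run of minimal homoclinics in which some entry is repeated. Each entry determines the next, so from there up to the index $N$ the chain is periodic and consists of minimal homoclinics. Therefore $\bu:=(u_N,\dotsc,u_q)$ is rooted. It has the same word as $\bw$.

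The list $\U_q$ has at least $N$ members besides the entries of $\bu$, and each has excess at least $\epsilon$. This shows $e(\bu)\leq e(\bw)$. If equality holds, then $\U_q$ has exactly $q+1$ members, so all steps are simple. Then \eqref{E:I} holds for $N\leq j<q$, and $\bu$ is congruent to $\bw$.
\end{proof}

\subsection*{Proof of Proposition~\ref{P:corr}}

Proposition~\ref{P:key} gives a congruent partner for those chains which have least excess among the rooted chains with their word. We have to get rid of this restriction.

Let $\bc$ be the word of some rooted chain. There are at most $\#M$ rooted chains with this word. Let $e_{\min}(\bc)$ be the least of their excesses. For $R\geq0$, an \emph{$R$-pair} for $\bc$ is a pair $(\bw,\bu)$ of congruent rooted chains with word $\bc$, belonging to $S'$ and $S$ respectively, whose excesses are at most $e_{\min}(\bc)+R$. Let $\nu_R(\bc)$ be the number of $R$-pairs. By Proposition~\ref{P:key},
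$$
1\leq\nu_R(\bc)\leq(\#M)^2.
$$
Hence the non-decreasing function $R\mapsto\min_\bc\nu_R(\bc)$ has a constant value $\nu\geq1$ for all $R$ greater than or equal to some $R_0$.

Given $R\geq R_0$, choose a word $\bc$ with $\nu_R(\bc)=\nu$. Then all its $R$-pairs are $R_0$-pairs. Let $(\bw,\bu)$ be one of them. Let $\bv$ be any chain in the same set as $\bw$ with $e(\bv)\leq R-2R_0$, and let $\bc_1$ be the word of the concatenation $\bw\bv$. We have
$$
e_{\min}(\bc_1)\leq e_{\min}(\bc)+R_0+e(\bv).
$$
Since excesses are positive, every $R_0$-pair for $\bc_1$ restricts to an $R$-pair for $\bc$. Restriction is injective, because a chain is determined by its first entry and its word. There are at least $\nu$ pairs of the first kind and exactly $\nu$ of the second. So $(\bw,\bu)$ extends to an $R_0$-pair $(\bw\bv,\bu\bv^*)$ for $\bc_1$.

The chain $\bv^*$ is congruent to $\bv$, and $|e(\bv^*)-e(\bv)|\leq2R_0$. The same estimate applies to initial segments. So, with $C:=4R_0$,
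\begin{equation}\label{E:bound}
\Bigl|\sum_{j=r}^s\bigl(e(v_j^*)-e(v_j)\bigr)\Bigr|\leq C\qquad\text{for all }r\leq s.
\end{equation}
The equality of the letters at the junction shows that $\kappa_R:=x(v_1^*)/x(v_1)$ depends only on the last entries of $\bw$ and $\bu$. Passing to a sequence $R\to\infty$, and reversing if necessary, we may assume that $\bw$ always lies in $\D'$ and $\bu$ in $\D$.

Say that $\kappa\in A$ \emph{fits} a chain $\bv$ in $\D'$ if there is a congruent chain $\bv^*$ in $\D$ which satisfies $x(v_1^*)=\kappa\,x(v_1)$ and \eqref{E:bound}. Let $K$ be the set of those $\kappa$ which fit all chains.

Take for $\bv$ a fixed minimal homoclinic, repeated more than $C/\delta$ times. By \eqref{E:bound} some entry of $\bv^*$ is minimal. By \eqref{E:cong} and the injectivity of $y$ this entry determines all earlier ones, and hence $\kappa$. So only finitely many $\kappa$ fit this chain, and $K$ is finite. For large $R$ the elements $\kappa_R$ belong to this finite set. One value therefore occurs for arbitrarily large $R$, and it lies in $K$. Thus $K\neq\emptyset$.

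Finally, let $\kappa\in K$ and $w\in\D'$. The partners of all chains $(w,v_1,\dotsc,v_q)$ begin with the same homoclinic $u$, namely the one with $x(u)=\kappa\,x(w)$. It satisfies $I(u)=I(w)$ and $|e(u)-e(w)|\leq C$. Define
$$
\kappa\cdot w:=y(w)/y(u).
$$
By \eqref{E:cong} this element fits every chain $(v_1,\dotsc,v_q)$, so it belongs to $K$. For given $w$ it determines $y(u)$, hence $u$, hence $\kappa$. So $\kappa\mapsto\kappa\cdot w$ is injective, and therefore a permutation of $K$. This proves Proposition~\ref{P:corr}, and with it Theorem~\ref{T:main}. \qed

\end{document}
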